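\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,bbm}
\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}

\newcommand{\RRR}{\mathbb{R}}
\newcommand{\ZZZ}{\mathbb{Z}}
\newcommand{\TTT}{\mathbb{T}}
\newcommand{\MMM}{\mathbb{M}}
\newcommand{\PPP}{\mathbb{P}}
\newcommand{\EEE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\mathrm{Re}}
\renewcommand{\Im}{\mathrm{Im}}

\begin{document}

\title{Persistent Currents in an Interacting Bose Gas\\ in the Thermodynamic Limit}
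\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The characteristic property of a superfluid is that a current around a ring does not decay, even when the container or impurities can absorb momentum. We derive this property from the many-body Schr\"odinger equation in the thermodynamic limit. We consider $N=\rho L^3$ bosons on a three-dimensional torus of side $L$, with a repulsive pair interaction of strength $\rho^{-1}$ and a weak external potential, which may be disordered and may fill the whole volume. The density $\rho$ is large and stays fixed while $L$ tends to infinity. Our first main result is that the circulation is quantized: at excitation energies of order $\rho L$, the total momentum has to be close to an integer multiple of $2\pi N/L$. Our second main result is that this integer is conserved by the time evolution for times up to $e^{c\rho L}$. We also show that the ground state energy responds to twisted boundary conditions like that of an almost complete superfluid. The proof does not go through Bose--Einstein condensation or an approximation of the ground state. It rests on an exact resampling of the particle positions which produces an independent uniform angle for most plaquettes of a lattice.
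\end{abstract}

\noindent
\textbf{MSC class:} 81V70, 82D50, 82C10, 35Q40

\section{Introduction}

Bogoliubov developed his theory of the weakly interacting Bose gas \cite{Bog} in order to explain superfluidity. The word covers two different effects \cite{Leggett}. One concerns equilibrium: the fluid stays at rest when its container is rotated slowly. The other concerns dynamics: once the fluid circulates around a ring, it continues to do so, although its momentum is not conserved and states of lower energy are available. The accepted explanation of such persistent currents is that the circulation is quantized, and that its allowed values are separated by large energy barriers \cite{Onsager,Feynman,Bloch}. The interaction is essential here. The ideal gas is fully condensed and has no such barriers.

Rigorous results are mostly confined to limits in which the size of the system is tied to a small parameter. The equilibrium effect was proved by Lieb, Seiringer and Yngvason \cite{LSY} in the Gross--Pitaevskii limit, and studied for a one-dimensional gas in a random potential in \cite{KMSY}. Bogoliubov's excitation spectrum, which enters Landau's criterion for superfluidity, was derived for mean-field bosons by Seiringer \cite{Seiringer}. Derezi\'nski and Napi\'orkowski \cite{DN} introduced the model with large volume $\Lambda$, large density $\rho$ and coupling constant $\rho^{-1}$, and obtained the spectrum for $\Lambda$ below a power of $\rho$. Sound waves in this model were derived by Deckert, Fr\"ohlich, Pickl and Pizzo \cite{DFPP}. Petrat, Pickl and Soffer \cite{PPS} extended their result to $\Lambda\ll\rho$ and justified the Bogoliubov time evolution for $\Lambda^3\ll\rho$; see \cite{LPS} for a gas with an impurity. Both \cite{DFPP} and \cite{PPS} point to the limit $\Lambda\to\infty$ at fixed $\rho$ as the hard open problem. In that order of limits, Ferretti \cite{Ferretti} recently proved the validity of the Hartree description on bounded time intervals, and a proof of ground state condensation for dilute hard spheres was presented in \cite{OpenAI}. None of these works addresses the lifetime of a current.

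In this article we prove both superfluid effects for the model of \cite{DN,DFPP,PPS}, placed on a torus of side $L$, at fixed large density and for all sufficiently large $L$. We add an external potential which is small, independently of $\rho$ and $L$. It changes the energy by an amount of order $N$ and destroys the conservation of momentum. In comparison, a current with a few quanta of circulation has an energy of order $\rho L=N/L^2$.

The first main result is that there are barriers between the quantized values of the momentum which are much higher than this energy. The second main result is that a state with $m$ quanta of circulation keeps its momentum for a time that is exponentially long in $L$. To our knowledge this is the first derivation of persistent currents from the Schr\"odinger dynamics of a three-dimensional continuum gas in the thermodynamic limit.

The difficulty is that these statements resolve energies of order $L$. Any expansion in $\rho^{-1}$ of finite order leaves errors of order $L^3$, and at fixed $\rho$ there is a positive density of regions where the mean-field picture is wrong. We therefore measure all energies from the exact ground state energy, which we never compute. We show that the distribution of the particles is a mixture of measures in which a few particles sit on ``conveyor belts'' along the edges of a lattice. Advancing the belts around a closed loop by one step only permutes the particles. Bose symmetry thus makes the wave function periodic in the position of the belts, and this periodicity quantizes the momentum.

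Several ideas in the proof have other origins. The link between superfluidity and permutations that wind around the torus is familiar from path integrals \cite{PC}. Peres and Sly \cite{PS} shift chains of points to study randomly perturbed lattices. To obtain exactly independent variables we use splitting constructions in the style of Nummelin \cite{Nummelin} and Edwards and Sokal \cite{ES}. The Fourier variables of the plaquette angles play the role of vortex lines, as in the duality for abelian lattice models \cite{FS}. The estimates with exponential weights and nested cutoffs follow Davies \cite{Davies} and Agmon \cite{Agmon}.

The results are stated in Section~\ref{sec_main}. Section~\ref{sec_density} contains the estimates that control the density of the gas uniformly in the volume. In Section~\ref{sec_quant} we construct the belts and prove the key Lemma~\ref{key}. The theorems are deduced from it in Section~\ref{sec_proofs}.

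\section{Main Results}\label{sec_main}

\subsection{Quantization of the Circulation}

Let $\TTT=\RRR^3/L\ZZZ^3$, $\Lambda=L^3$ and $N=\rho\Lambda\in\mathbb{N}$. We study the Hamiltonian
\begin{equation}\label{H}
H_N=\sum_{j=1}^N\big(-\Delta_j+U(x_j)\big)+\frac1\rho\sum_{1\leq j<k\leq N}v(x_j-x_k)
\end{equation}
on the symmetric functions in $L^2(\TTT^N)$, where $v$ is periodized.

\begin{assumption}\label{ass}
The interaction $v\in C_c^\infty(\RRR^3)$ is even and not identically zero, $v\geq0$, and its Fourier transform satisfies $\hat v\geq0$. The potential $U\in C^\infty(\TTT)$ is real, and its first and second partial derivatives are bounded by one in absolute value.
\end{assumption}

The potential $U$ may depend on $L$ and $\rho$ in an arbitrary way. We write $E_0$ for the ground state energy, $\Psi_0>0$ for the normalized ground state, and $\Ht=H_N-E_0$. By the Perron--Frobenius theorem, $\Ht\geq0$ also holds on all of $L^2(\TTT^N)$. The circulation in the first coordinate direction is
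\begin{equation}
\cC=\frac{L}{2\pi N}\sum_{j=1}^N\Big(-i\frac{\partial}{\partial x_j^1}\Big).
\end{equation}
This is the total momentum in units of $2\pi N/L$. Its spectrum is $N^{-1}\ZZZ$, so there is no kinematic reason for it to be close to an integer.

\begin{notation}
We say that a statement holds \emph{in the thermodynamic limit} if the following is true. There are $\rho_0,u_0>0$, depending only on $v$ and on the parameters named in the statement, and for every $\rho\geq\rho_0$ there is an $L_0$, such that the statement holds for all $L\geq L_0$ and all $U$ as in Assumption~\ref{ass} with $\|U\|_\infty\leq u_0$.
\end{notation}

\begin{theorem}\label{thm_barrier}
Let $K\geq1$ and $0<\varepsilon<1/4$. In the thermodynamic limit, every normalized symmetric $\Psi$ in the range of $\one(\dist(\cC,\ZZZ)\geq\varepsilon)$ satisfies
\begin{equation}
\langle\Psi,H_N\Psi\rangle\geq E_0+K\rho L .
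\end{equation}
\end{theorem}

This should be compared with the flowing states
\begin{equation}\label{boost}
\Psi^{(m)}=\exp\Big(\frac{2\pi i m}{L}\sum_{j=1}^Nx_j^1\Big)\Psi_0,\qquad m\in\ZZZ,
\end{equation}
which have mean circulation $m$ and energy $E_0+4\pi^2m^2\rho L$. Since $K$ is arbitrary, the barrier between two of them can be made much higher than their excitation energies.

\begin{remark}
~
\begin{itemize}
\item[(a)] The theorem is false for the ideal gas. If $v=U=0$ and $k$ particles are moved to the first plane wave, then $\cC=k/N$ and the energy is at most $4\pi^2\rho L$.
\item[(b)] For $U=0$ the theorem is a statement about the energy-momentum spectrum at momenta of order $N/L$. It does not give Landau's linear lower bound at bounded momenta, which is part of the conjecture in \cite{CDZ}.
\end{itemize}
\end{remark}

Theorem~\ref{thm_barrier} follows from the next lemma, whose proof takes up most of the article. We set
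\begin{equation}
D=2\pi i\,\cC=\frac LN\sum_{j=1}^N\frac{\partial}{\partial x_j^1},\qquad \cE=K\rho L,
\end{equation}
and denote by $\Pi$ the spectral projection $\one(\Ht\leq\cE)$ on the symmetric functions.

\begin{lemma}\label{key}
Let $K\geq1$. There are $C,c>0$ such that, for every sufficiently small $\delta>0$, the following holds in the thermodynamic limit. If $\Psi=\Pi\Psi$ is normalized, $\vartheta\in\RRR$ and $\|D\Psi-i\vartheta\Psi\|\leq\delta$, then $\dist(\vartheta,2\pi\ZZZ)\leq C\delta^c$.
\end{lemma}

\subsection{Persistent Currents}

For the dynamics we assume that the Fourier coefficients of $U$ vanish for momenta $|p|>L$. This only excludes wavelengths shorter than $2\pi/L$.

\begin{theorem}\label{thm_dyn}
Let $K\geq1$, $0<\varepsilon<1/4$, $c=\varepsilon/15$ and $Q_m=\one(|\cC-m|\leq\varepsilon)$. Assume that $\hat U(p)=0$ for $|p|>L$. In the thermodynamic limit the following holds for all $|t|\leq e^{c\rho L}$.
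\begin{itemize}
\item[(a)] For all $m\in\ZZZ$,
\begin{equation}
\Big\|\Big(1-\sum_{k\in\ZZZ}Q_k\Big)\Pi\Big\|\leq e^{-c\rho L},\qquad \big\|\,[Q_m,e^{-itH_N}]\,\Pi\,\big\|\leq e^{-c\rho L}.
\end{equation}
\item[(b)] If $4\pi^2m^2\leq K-1$, then
\begin{equation}
\big\|(1-Q_m)\,e^{-itH_N}\Psi^{(m)}\big\|\leq\frac{C}{\sqrt{\rho L}},
\end{equation}
where $C$ depends only on $K$ and $\varepsilon$.
\end{itemize}
\end{theorem}

Part (a) says that the low energy subspace splits into sectors labeled by an integer, and that the dynamics does not mix them. Part (b) says that a gas set in motion with momentum $2\pi mN/L$ still has this momentum, up to $2\pi\varepsilon N/L$ and with probability tending to one, after an exponentially long time.

\begin{remark}
~
\begin{itemize}
\item[(a)] Adding a potential $U'$ changes the propagator by at most $|t|N\|U'\|_\infty$. Hence, for potentials that are bounded and analytic in a fixed strip, currents persist up to times $e^{c'L}$.
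\item[(b)] For given $\rho$ and $u_0$ we treat a bounded number of quanta, and the bound tends to infinity as $\rho\to\infty$ and $u_0\to0$. The velocity is thus of order $L^{-1}$. At a fixed positive velocity one expects the disorder to nucleate vortex rings at a positive rate per volume, so that the lifetime would not diverge with $L$. We do not treat positive temperature.
\end{itemize}
\end{remark}

\subsection{Response to a Twist}

The equilibrium effect is described, as in \cite{LSY}, by replacing $-i\nabla_j$ with $-i\nabla_j-(\theta/L,0,0)$ in \eqref{H}. This gives
\begin{equation}\label{Htheta}
H_N(\theta)=H_N+\rho L\,(\theta^2-4\pi\theta\,\cC).
\end{equation}
Let $E(\theta)$ be its bosonic ground state energy. The coefficient of $\theta^2\rho L$ in $E(\theta)-E_0$ is interpreted as the superfluid fraction.

\begin{theorem}\label{thm_twist}
Let $\varepsilon>0$. In the thermodynamic limit, for all $\theta\in\RRR$,
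\begin{equation}
\dist(\theta,2\pi\ZZZ)^2-\varepsilon\leq\frac{E(\theta)-E_0}{\rho L}\leq\dist(\theta,2\pi\ZZZ)^2 .
\end{equation}
\end{theorem}

The three theorems are proved in Section~\ref{sec_proofs}.

\section{Control of the Density}\label{sec_density}

\subsection{A Local Energy Inequality}

For a configuration $X=(x_1,\ldots,x_N)$ let $\mu=\sum_j\delta_{x_j}$, and let
\begin{equation}
h=\frac{v*\mu}{\hat v(0)},\qquad \hat v(0)=\int v,
\end{equation}
be the local density. Its mean over $\TTT$ is $\rho$. The following inequality has an error proportional to the volume of the region we look at, however large the torus is.

\begin{lemma}\label{local}
There are $c,C,\eta_0>0$, depending only on $v$, with the following property. Let $\eta\leq\eta_0$ and $\rho^{-1}+\|U\|_\infty\leq\eta^2$. Let $w$ be Lipschitz on $\TTT$ with $0<w\leq1$ and $|\nabla w|\leq\eta w$. Then, on all of $L^2(\TTT^N)$,
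\begin{equation}\label{local_eq}
\Ht\geq\frac{c\eta^2}{\rho}\int w\,(h-\rho)^2-C\eta^4\rho\int w .
\end{equation}
\end{lemma}

\begin{proof}
Put $\chi=\eta^2(w+\Lambda^{-1}\int w)$ and $\varphi=(\chi/\int\chi)^{1/2}$. We remove each particle with probability $\chi(x_j)$ and put it back in the state $\varphi$. That is, we apply in each tensor factor the unital completely positive map
\begin{equation*}
A\mapsto\sqrt{1-\chi}\,A\,\sqrt{1-\chi}+\langle\varphi,A\varphi\rangle\chi .
\end{equation*}
The image $H'$ of $H_N$ satisfies $H'\geq E_0$, so $\Ht\geq H_N-H'$. By the IMS formula, the one-body energy of particle $j$ increases by at most $C\eta^2\chi(x_j)$.

Let $\bar\rho=\int\chi\,d\mu/\int\chi$ and $\nu=\mu-\bar\rho\,dx$. In the interaction, $\mu$ is replaced by $\mu-\chi\nu$, up to diagonal terms bounded by $C\rho^{-1}\int\chi\,d\mu$. Since $\int\chi\,d\nu=0$, we obtain
\begin{equation*}
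\Ht\geq\frac1{2\rho}\iint v(x-y)\big[\chi(x)+\chi(y)-\chi(x)\chi(y)\big]d\nu(x)\,d\nu(y)-C\eta^2\bar\rho\int\chi .
\end{equation*}
Where $v(x-y)\neq0$, the bracket is $(2+O(\eta^2))\sqrt{\chi(x)\chi(y)}$. The quadratic form $q$ with kernel $v(x-y)\sqrt{\chi(x)\chi(y)}$ is nonnegative because $\hat v\geq0$. As $|\nu|=\nu+2\bar\rho\,dx$, we have $q(|\nu|)\leq2q(\nu)+C\bar\rho^2\int\chi$. For small $\eta$ it follows that
\begin{equation*}
\Ht\geq\frac{q(\nu)}{2\rho}-C\eta^2\,\frac{\bar\rho^2+\rho^2}{\rho}\int\chi .
\end{equation*}
Next, $\hat v\leq\hat v(0)$ gives $\hat v(0)q(\nu)\geq\|v*(\sqrt\chi\,\nu)\|_2^2$. Moreover, $v*(\sqrt\chi\,\nu)$ differs from $\hat v(0)\sqrt\chi\,(h-\bar\rho)$ by at most $C\eta\sqrt\chi\,(h+\bar\rho)$. Therefore
\begin{equation*}
q(\nu)\geq c\int\chi(h-\bar\rho)^2-C\eta^2\bar\rho^2\int\chi .
\end{equation*}
Finally, $\chi\geq\frac12\Lambda^{-1}\int\chi$ and Jensen's inequality show that $(\rho-\bar\rho)^2\int\chi\leq2\int\chi(h-\bar\rho)^2$. So we may replace $\bar\rho$ by $\rho$ everywhere, at the cost of changing the constants.
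\end{proof}

\subsection{A Positive Path Measure}\label{sec_path}

From here until the end of Section~\ref{sec_key} we fix a normalized $\Psi=\Pi\Psi$. Define the positive symmetric functions
\begin{equation}
\Phi_0=(\Ht+1)^{-1}\big|(\Ht+1)e^{2\Ht}\Psi\big|,\qquad\Phi_1=e^{-\Ht}\Phi_0,\qquad\Phi=e^{-\Ht}\Phi_1 .
\end{equation}
Their norms are at most $e^{3\cE}$. The resolvent and the semigroup preserve positivity, so $|\Psi|\leq\Phi$ and $(\Ht+1)\Phi\geq0$. The smooth symmetric function $F=\Psi/\Phi$ therefore satisfies $|F|\leq1$ and
\begin{equation}\label{dirichlet}
\int|\nabla F|^2\Phi^2=\langle\Psi,\Ht\Psi\rangle-\int|F|^2\,\Phi\,\Ht\Phi\leq\cE+1 .
\end{equation}

Let $V$ be the total potential in \eqref{H}. On paths $X(t)\in\TTT^N$, $-1\leq t\leq1$, we consider the measure
\begin{equation}
d\MMM=\Phi_1(X(-1))\,e^{-\int_{-1}^1(V(X(t))-E_0)dt}\,\Phi_1(X(1))\,d\mathbb{W}.
\end{equation}
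Here $\mathbb{W}$ is Wiener measure with generator $\sum_j\Delta_j$, started from Lebesgue measure. We write $X=X(0)$ and $x_j=x_j(0)$. By the Feynman--Kac formula, the marginal of $X$ is $\Phi^2dX$. Consequently
\begin{equation}\label{PM}
\PPP:=|F(X)|^2\,\MMM\ \text{ is a probability measure},\qquad\PPP\leq\MMM,\qquad\MMM(\text{all paths})\leq e^{6\cE}.
\end{equation}
We write $\EEE$ for the expectation under $\PPP$. Increments and diameters of paths refer to continuous lifts to $\RRR^3$.

We will move the point $x_j$ by adding a multiple of the tent function $1-|t|$ to its path. Write
\begin{equation*}
x_j(t)=\bar x_j(t)+(1-|t|)\,r_j,\qquad r_j=x_j(0)-\tfrac12\big(x_j(1)+x_j(-1)\big).
\end{equation*}
Under $\mathbb{W}$ the $r_j$ are standard Gaussian vectors, independent of the paths $\bar x_j$. Under $\MMM$, given the $\bar x_j$, they have a density proportional to $e^{-S}$, where
\begin{equation}\label{action}
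S=\frac12\sum_j|r_j|^2+\int_{-1}^1V(X(t))\,dt .
\end{equation}
We let $D$ act on functions of the paths as $\frac LN\sum_j\partial/\partial r_j^1$. On functions of $X$ this agrees with the earlier definition. The pair interaction is annihilated by $D$, so
\begin{equation}\label{sigma}
\sigma:=\frac12DS=\frac{L}{2N}\sum_j\Big(r_j^1+\int_{-1}^1(1-|t|)\,\partial_1U(x_j(t))\,dt\Big),\qquad|D\sigma|\leq\frac1{\rho L}.
\end{equation}

\begin{lemma}\label{transl}
If $\|D\Psi-i\vartheta\Psi\|\leq\delta\leq1$ and $\rho L\geq\delta^{-1}$, then
\begin{equation}
\int\big|DF-(i\vartheta+\sigma)F\big|^2d\MMM\leq C\sqrt K\,\delta .
\end{equation}
Moreover, the ground state satisfies $\|D\Psi_0\|^2\leq(\rho L)^{-1}$.
\end{lemma}

\begin{proof}
Let $s=D\log\Phi$. For a smooth function $\phi(X)$, integration by parts in $r$ gives $\int D\phi\,d\MMM=\int2\sigma\phi\,d\MMM$ and $\int D^2\phi\,d\MMM=\int(4\sigma^2-2D\sigma)\phi\,d\MMM$. Comparing with integration by parts against $\Phi^2dX$, we find
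\begin{equation}\label{condvar}
\MMM[\sigma\,|\,X]=-s,\qquad\MMM[(\sigma+s)^2\,|\,X]=\tfrac12Ds+\tfrac12\MMM[D\sigma\,|\,X].
\end{equation}
We have $D\Psi=\Phi DF+s\Psi$, and $\|\Phi DF\|^2\leq(\cE+1)/(\rho L)\leq2K$ by \eqref{dirichlet}. Since $s$ and $\vartheta$ are real, $\|s\Psi\|\leq\|(s-i\vartheta)\Psi\|\leq3\sqrt K$. Hence
\begin{equation*}
\int|\Psi|^2Ds=-2\,\Re\langle s\Psi,(D-i\vartheta)\Psi\rangle\leq6\sqrt K\,\delta .
\end{equation*}
By \eqref{condvar}, $\EEE(\sigma+s)^2\leq C\sqrt K\delta$. The first claim now follows from the identity
\begin{equation*}
DF-(i\vartheta+\sigma)F=\Phi^{-1}(D-i\vartheta)\Psi-(s+\sigma)F .
\end{equation*}
For $\Psi=\Psi_0$ we have $\Phi=\Psi_0$ and $\MMM=\PPP$, so $\|D\Psi_0\|^2=\EEE s^2\leq\EEE\sigma^2=\frac12\EEE D\sigma$.
\end{proof}

\subsection{Large Deviations}

We partition $\TTT$ into cubic \emph{blocks} of side $R$. The number $R$ is large, depending only on $v$, and $v$ is supported in the ball of radius $R/4$. To make $L/R$ an integer we may increase $R$ by a factor of at most two, and all constants are uniform under this change. Particle $j$ is called \emph{$M$-regular} if its path has diameter at most $M$ and
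\begin{equation}\label{crowd}
\frac1\rho\int_{-1}^1\#\big\{i:|x_i(t)-x_j(t)|\leq13R\big\}\,dt\leq M .
\end{equation}

\begin{lemma}\label{tails}
Let $R$ be large enough and $\rho^{-1}+\|U\|_\infty\leq R^{-2}$. For every $\beta>0$ there are $M,c>0$, depending only on $v$ and $\beta$, with the following property. Let $\cA$ be a union of blocks and $m=\rho\operatorname{vol}(\cA)$. For large $L$, each of the following events has $\MMM$-measure at most $e^{7\cE-cm}$.
\begin{itemize}
\item[(a)] Fewer than $m/16$ of the points $x_j$ lie in $\cA$.
\item[(b)] At least $\beta m$ particles with $x_j\in\cA$ are not $M$-regular.
\end{itemize}
\end{lemma}

\begin{proof}
We use Lemma~\ref{local} with $\eta=1/R$ and $w=e^{-\eta\dist(\cdot,\cA)}$, for which $\rho\int w\leq Cm$. For a function $b$ with $|b|\leq w$ let $\Theta(X)=\int b\,(h-\rho)$. Then $|\nabla\Theta|^2\leq C\sum_jw(x_j)\leq C\int wh$. By Young's inequality and \eqref{local_eq},
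\begin{equation*}
\eta^3\Theta+\eta^6|\nabla\Theta|^2\leq\Ht+C\eta^4m .
\end{equation*}
For $\phi_t=e^{t\eta^3\Theta}e^{-t\Ht}\phi$ we have $\frac{d}{dt}\|\phi_t\|^2=2\langle\phi_t,(\eta^3\Theta+t^2\eta^6|\nabla\Theta|^2-\Ht)\phi_t\rangle$. Thus
\begin{equation}\label{davies}
\big\|e^{\eta^3\Theta}e^{-\Ht}\big\|\leq e^{C\eta^4m},
\end{equation}
with $C$ independent of $\eta$.

(a) Let $-b$ be the indicator function of the cubes of side $R/2$ concentric with the blocks of $\cA$. On the event in question, $\Theta\geq m/8-m/16$. By \eqref{davies} its measure is at most $\exp(6\cE-\eta^3m/8+2C\eta^4m)$. This proves (a) once $R$ is large, and we now fix $R$.

(b) We first count particles with long paths. Let $b_j(t)\in\RRR^3$ be deterministic and piecewise constant. Inserting $\exp\sum_j\int b_j\cdot dx_j$ into the Feynman--Kac formula for $e^{-2\Ht}$ replaces $\Delta_j$ by $(\nabla_j+b_j)^2$. The resulting operator on $L^2(\TTT^N)$ has norm at most $\exp\sum_j\int|b_j|^2dt$. So if we require a given coordinate of a given particle to increase by at least $y$ during a given interval of length $\tau$, we gain a factor $e^{-y^2/4\tau}$ in the operator norm. The same holds for a decrease, and the factors for different particles multiply.

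A path of diameter at least $k\geq1$ has such an increment, with $y=ck2^{-i/4}$, on some dyadic interval of length $2^{-i}$. We sum over these possibilities. It follows that restricting $e^{-2\Ht}$ to paths with diameters at least $k_j$, for $j$ in a set $J$, gives an operator of norm at most $\prod_{j\in J}Ce^{-ck_j^2}$.

Let $Z$ be the number of particles with $x_j\in\cA$ whose path has diameter at least $M_1\in\mathbb{N}$. If the diameter lies in $[k,k+1)$, both ends of the path are within distance $k+1$ of $\cA$. Expanding $2^Z$ as a sum over subsets $J$, we get
\begin{align*}
\int2^Zd\MMM&\leq\sum_J\sum_{k_j\geq M_1}\int\Phi_1^2\prod_{j\in J}Ce^{-ck_j^2}\,\one\big(\dist(x_j,\cA)\leq k_j+1\big)\,dX\\
&\leq\int\Phi_1^2\,e^{\kappa\sum_jw(x_j)}dX,
\end{align*}
where $\kappa\to0$ as $M_1\to\infty$. Take $b=w$, so that $\sum_jw(x_j)\leq C(\Theta+Cm)$. For small $\kappa$ the last exponential is at most $e^{C\kappa m}(1+e^{2\eta^3(\Theta-m)})$. By \eqref{davies} the integral is then at most $2e^{6\cE+C\kappa m}$. This controls the event $Z\geq\beta m/2$ if $M_1$ is large.

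Let $W$ be the sum of the left side of \eqref{crowd} over the other particles with $x_j\in\cA$. These particles stay within distance $M_1$ of $\cA$. Therefore $W\leq C_{M_1}\rho^{-1}\int_{-1}^1dt\int wh_t^2$, where $h_t$ is the local density of $X(t)$. By \eqref{local_eq} and the Feynman--Kac formula, $\int e^{c'W}d\MMM\leq e^{6\cE+m}$ for some $c'=c'(M_1)>0$. At most $W/M$ of these particles violate \eqref{crowd}. Markov's inequality with $M$ large finishes the proof.
\end{proof}

We subdivide the blocks into cubic \emph{cells} of side $\ell\leq1$. They are indexed by $z\in\ZZZ_n^3$, where $n=L/\ell$. Let $N_z$ be the number of points $x_j$ in cell $z$. On this small scale we only need a bound on average.

\begin{lemma}\label{cells}
We have $\EEE\sum_z|N_z-\rho\ell^3|\leq C_\ell\sqrt\kappa\,N$, where $\kappa=\rho^{-1}+\|U\|_\infty+KL^{-2}$.
\end{lemma}

\begin{proof}
Under $\PPP$, the law of $X$ is $|\Psi|^2dX$. The constant trial state gives $E_0\leq(\frac12\hat v(0)+\|U\|_\infty)N$. Using $0\leq\hat v\leq\hat v(0)$ we deduce
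\begin{equation*}
\|\nabla\Psi\|^2+\rho^{-1}\,\EEE\int(h-\rho)^2\leq C\kappa N .
\end{equation*}
In particular, $\EEE\int|h-\rho|\leq C\sqrt\kappa N$.

The difference between $N_z$ and the integral of $h$ over cell $z$ has the form $\sum_j\phi(x_j)$. Here $|\phi|\leq1$, $\int\phi=0$, and $\phi$ is supported in a cube $B_z$ of bounded side. Condition on which particles are in $B_z$, say $k$ of them, and on the positions of the others. Let $\mathrm{Ent}$ be the entropy of the conditional law relative to the uniform law on $B_z^k$. By Hoeffding's inequality and the entropy inequality, the conditional mean of $|\sum_j\phi(x_j)|$ is at most $C\sqrt{k(1+\mathrm{Ent})}$. The logarithmic Sobolev inequality on $B_z^k$ holds with a constant independent of $k$ (see \cite{BGL}). It bounds the average of $\mathrm{Ent}$ by $C\sum_j\|\one(x_j\in B_z)\nabla_j\Psi\|^2$. Summing over $z$ with the Cauchy--Schwarz inequality gives $C_\ell\sqrt{N(\Lambda+\|\nabla\Psi\|^2)}\leq C_\ell\sqrt\kappa N$.
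\end{proof}

\section{From Bose Symmetry to Quantized Circulation}\label{sec_quant}

We now assume the hypotheses of Lemma~\ref{key}. The parameters are chosen in the following order, each sufficiently small or large depending on the previous ones:
\begin{equation}\label{order}
K,\qquad\delta\text{ small},\qquad M\text{ and }n_0\text{ large},\qquad\ell\text{ small},\qquad\rho^{-1}\text{ and }u_0\text{ small},\qquad L\text{ large}.
\end{equation}
Here $M$ is given by Lemma~\ref{tails} with $\beta=\delta$. We take $M\geq M_0$, where $M_0$ belongs to $\beta=1/32$. Constants $C,c$ without further qualification depend only on $v$. We write $\delta'$ for any quantity of the form $C_K\delta^c$.

A random subset $\cB$ of a finite set is called \emph{$\alpha$-sparse} if
\begin{equation}\label{sparse}
\MMM(\cA\subset\cB)\leq e^{7\cE}\alpha^{|\cA|}\quad\text{for every deterministic set }\cA .
\end{equation}
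By \eqref{PM}, a bound $\alpha^{|\cA|}$ on a conditional probability is sufficient for this. A union of $k$ sets that are $\alpha$-sparse is $k\alpha^{1/k}$-sparse.

\subsection{Construction of the Conveyor Belts}\label{sec_belts}

We view $\ZZZ_n^3$ as a cubical complex with boundary operator $\partial$. For an edge $e=(z,z+\hat e)$, where $\hat e$ is a coordinate unit vector, put
\begin{equation*}
Q_e(t)=\ell\big(z+t\hat e+[0,1)^3\big),\quad0\leq t\leq1,\qquad Q_e=Q_e(0)\cup Q_e(1).
\end{equation*}
We add auxiliary random variables to $\MMM$ in three steps. Each step uses a probability kernel, so \eqref{PM} and the law of the paths are unaffected.

\medskip\noindent
\textbf{Step 1: anchors.} Independently for each $j$, choose uniformly one of the $27$ blocks that equal or touch the block containing $x_j$. We call it the \emph{anchor} of $j$. Let $y_j$ be its center and $A_j\ni x_j$ the concentric cube of side $3R$. The reduced path
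\begin{equation*}
\tilde x_j(t)=x_j(t)-(1-|t|)(x_j-y_j)
\end{equation*}
stays within distance $3R$ of the true path. Let $\omega_1$ consist of the anchors and the reduced paths. Given $\omega_1$, the configuration $X\in\prod_jA_j$ has a density proportional to $e^{-S}$.

Call $j$ \emph{$M$-calm} if $\tilde x_j$ has diameter at most $M+6R$, and \eqref{crowd} holds for the reduced paths with $7R$ in place of $13R$. This depends only on $\omega_1$, and every $M$-regular particle is $M$-calm. For a calm particle $j$, the terms of $S$ that involve $x_j$ and their gradients in $x_j$ have absolute values that sum to at most $C_M$, uniformly on $\prod_iA_i$.

A block is \emph{rich} if it is the anchor of at least $\rho R^3/1000$ particles that are $M_0$-calm. By Lemma~\ref{tails}, the blocks containing fewer than $\rho R^3/32$ particles that are $M_0$-regular form an $e^{-c\rho}$-sparse set. Each particle picks its own block with probability $1/27$. By the binomial tail bound, the blocks that are not rich form an $e^{-c\rho}$-sparse set as well.

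\medskip\noindent
\textbf{Step 2: labels and candidates.} Each $x_j$ lies in six of the sets $Q_e$. Independently for each $j$, choose one of these edges uniformly and call it the \emph{label} $e_j$. Particle $j$ is \emph{eligible} if it is $M$-calm and $Q_{e_j}\subset A_j$. Let $n_e$ be the number of eligible particles with label $e$, and $\bar n=\rho\ell^3/3$. We claim that
\begin{equation}\label{ne}
\EEE\sum_e|n_e-\bar n|\leq C\delta N .
\end{equation}
Indeed, given $X$, the number of particles with label $(z,z')$ is binomial with mean $(N_z+N_{z'})/6$, and Lemma~\ref{cells} applies. By Lemma~\ref{tails} with $\cA=\TTT$, the expected number of particles that are not calm is at most $2\delta N$. The inclusion $Q_{e_j}\subset A_j$ can only fail in cells at the boundary of a block. These make up a fraction at most $6\ell/R$ of all cells. This proves \eqref{ne}.

We also need a lower bound on $n_e$ outside a sparse set. Given $\omega_1$ and all other positions, an $M_0$-calm particle has a probability density of at least $c$ on $A_j$. So it receives any given label $e$ that starts in its anchor with probability at least $c\ell^3$. Let $\cA$ be a set of edges that start in rich blocks. Integrating over one particle at a time, we obtain
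\begin{equation*}
\MMM\Big[\exp\Big(-\sum_{e\in\cA}n_e\Big)\,\Big|\,\omega_1\Big]\leq e^{-2c_1\bar n|\cA|},
\end{equation*}
where $c_1>0$ depends only on $v$. Together with Step 1, this shows that the edges with $n_e<c_1\bar n$ form a $\delta$-sparse set for large $\rho$.

On every edge with $n_e\geq c_1\bar n$ we choose, uniformly and independently, $n_0$ of its eligible particles as \emph{candidates}. Let $\omega_2$ consist of $\omega_1$, the labels, the identities of the candidates, and the positions of all other particles. Given $\omega_2$, the positions $X_e\in Q_e^{n_0}$ of the candidates have a joint density proportional to
\begin{equation}\label{factors}
\prod_e\phi_e(X_e)\prod_{\{e,e'\}}\phi_{ee'}(X_e,X_{e'}),\qquad1-\delta\leq\phi_e\leq1,\qquad1-\frac{Cn_0^2}{\rho}\leq\phi_{ee'}\leq1 .
\end{equation}
The factor $\phi_{ee'}$ contains the interactions between the candidates of two different edges. It is only needed for edges within distance $2M+CR$ of each other. All remaining terms of $S$ go into the $\phi_e$, which we normalize to have maximum one. The oscillation of $\log\phi_e$ is at most $C_Mn_0\ell$, which is less than $\delta$ by the choice of $\ell$.

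\medskip\noindent
\textbf{Step 3: belts.} Independently of everything so far, take independent variables $u_p$ for the plaquettes and $\zeta_e$ for the edges. The $u_p$ are uniform in $[0,1]$, and the $\zeta_e\in(-1,1)$ have a density proportional to $(1-\zeta_e^2)^2$. Set
\begin{equation}
\xi=\partial u+\zeta .
\end{equation}
Every edge belongs to four plaquettes, two with each sign. So $\xi_e\in[-3,3]$, and its fractional part is uniform. Write $[t]=\min(1,\max(0,t))$. The \emph{belt} on $e$ consists of the six cubes $Q_e([\xi_e-i])$, $i=-3,\ldots,2$. Almost surely exactly one of them is in transit, and the others coincide with one of the two end cells.

Let $\mathcal{Y}$ be the set of configurations of $n_0-6$ points in $Q_e$ such that every cube $Q_e(t)$ contains at most $(\frac12+\delta)n_0-6$ of them. For large $n_0$ it has uniform probability at least $1-\delta$. For an ordered tuple $I=(I_{-3},\ldots,I_2)$ of distinct candidates of $e$, define
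\begin{equation}\label{gI}
g_{e,I}=\frac{1-\delta}{(1+2\delta)^6}\,\one\big((x_j)_{j\notin I}\in\mathcal{Y}\big)\prod_{i=-3}^2\frac2{n_0}\,\one\big(x_{I_i}\in Q_e([\xi_e-i])\big),
\end{equation}
where $j$ runs over the remaining candidates of $e$. If some $g_{e,I}$ is nonzero, every cube contains at most $(\frac12+\delta)n_0$ candidates. Hence $\sum_Ig_{e,I}\leq1-\delta\leq\phi_e$. The uniform average of $\sum_Ig_{e,I}$ over $X_e$ is at least $1-C\delta$.

Given all previous variables, we make the following independent choices. On each edge with candidates we select the tuple $I$ with probability $g_{e,I}/\phi_e$, and with the remaining probability the edge \emph{fails}. Each pair $\{e,e'\}$ in \eqref{factors} is declared inactive with probability $(1-Cn_0^2/\rho)/\phi_{ee'}$, and \emph{active} otherwise. An edge is \emph{good} if a tuple has been selected on it and it belongs to no active pair. Let $\cB$ be the set of all other edges, and $\cX_0$ the set of plaquettes that contain an edge of $\cB$.

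Finally, let $\omega$ consist of $\omega_2$, the choices just made, the positions of all particles except those in the tuples of good edges, the $u_p$ with $p\in\cX_0$, and the $\zeta_e$ with $e\in\cB$.

\begin{lemma}\label{belts}
~
\begin{itemize}
\item[(a)] The sets $\cB$ and $\cX_0$ are $\delta'$-sparse.
\item[(b)] On a good edge $e=(z,z+\hat e)$, define $s_e=(s_{e,i})_i\in[0,1)^{18}$ by
\begin{equation}\label{position}
x_{I_i}=\ell\big(z+[\xi_e-i]\,\hat e+s_{e,i}\big).
\end{equation}
Under $\MMM$ and given $\omega$, the variables $u_p$ with $p\notin\cX_0$ and $\zeta_e,s_e$ with $e\notin\cB$ are independent. The $u_p$ and $\zeta_e$ have their original laws, and the $s_e$ are uniform.
\item[(c)] Given the paths, anchors, labels and $\xi$, a particle $j$ with label $e$ is selected as $I_i$ with probability at most $2\max(n_e,c_1\bar n)^{-1}\one\big(x_j\in Q_e([\xi_e-i])\big)$.
\end{itemize}
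\end{lemma}

\begin{proof}
(a) Given $\omega_2$, $\xi$ and the other positions, the density of $X_e$ relative to the uniform law is at most $2\phi_e$ for large $\rho$. So $e$ fails with conditional probability at most $C\delta$. Integrating over one edge at a time shows that the failing edges are $C\delta$-sparse. A pair is active with conditional probability at most $Cn_0^2/\rho$, and the number of pairs containing a given edge is bounded independently of $\rho$ and $L$. So the edges in active pairs are $\delta$-sparse for large $\rho$. With Step 2, this proves the claim for $\cB$. If $\cB$ is $\alpha$-sparse, then $\cX_0$ is $4\alpha^{1/4}$-sparse.

(b) We multiply \eqref{factors} by the law of $(u,\zeta)$ and by the probabilities of the choices. For a good edge, $\phi_e$ is replaced by $g_{e,I}$, and all its pair factors become constants. The remaining factors involve only $X_e$ and $\xi_e$ with $e\in\cB$, and these are determined by $\omega$. So are the indicator functions of $\mathcal{Y}$. What is left is the law of $(u,\zeta)$ times the indicator functions of the cubes in \eqref{gI}.

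(c) The particle can only be a candidate if $n_e\geq c_1\bar n$, and then with probability at most $n_0/n_e$. The sum of $g_{e,I}/\phi_e$ over the tuples with $I_i=j$ is at most $2/n_0$ times the indicator function.
\end{proof}

\subsection{Flows That Avoid the Defects}

We identify plaquettes with the links of the dual lattice. A set of plaquettes then splits into vertex-disjoint connected components $\Gamma$, and $|\Gamma|$ denotes the number of links.

\begin{definition}
A set $\cX$ of plaquettes is \emph{$(\alpha,K')$-thin} if the following two conditions hold.
\begin{itemize}
\item[(i)] Its components with $|\Gamma|\geq\sqrt n$ have total size at most $K'n$.
\item[(ii)] For every lattice cube $Q$ of side $\lfloor n^{9/10}\rfloor$, the components with $|\Gamma|<\sqrt n$ that meet $Q$ satisfy $\sum|\Gamma|^3\leq\alpha|Q|$.
\end{itemize}
\end{definition}

\begin{lemma}\label{Omega}
There are a number $K'$ independent of $L$ and an event $\Omega$ determined by $\omega$, with $\PPP(\Omega)\geq3/4$, on which the following holds. The set $\cX_0\cup\cX_1$ is $(\delta',K')$-thin for every set $\cX_1$ of at most $n/\delta$ plaquettes, and
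\begin{equation}\label{onOmega}
\sum_e|n_e-\bar n|\leq\sqrt\delta\,N,\qquad|\cB|\leq\delta'n^3 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{belts}, $\cX_0$ is $\alpha$-sparse with $\alpha=\delta'$. Call a connected set of links \emph{dense} if at least half of it lies in $\cX_0$. Let $0\leq\phi(\Gamma)\leq|\Gamma|$, and let $Z$ be the maximum of $\sum\phi(\Gamma)$ over families of disjoint dense sets. Then $e^Z$ is bounded by the sum of $\prod(e^{\phi(\Gamma)}-1)$ over all such families, including the empty one. By \eqref{sparse},
\begin{equation*}
\int e^Zd\MMM\leq\exp\Big(7\cE+\sum_{\Gamma\text{ connected}}(2\sqrt\alpha)^{|\Gamma|}\big(e^{\phi(\Gamma)}-1\big)\Big).
\end{equation*}
There are at most $C^k$ connected sets of $k$ links through a given vertex. For $\phi(\Gamma)=|\Gamma|\one(|\Gamma|\geq\sqrt n)$ the sum in the exponent is therefore at most one. For $\phi(\Gamma)=n^{-1}|\Gamma|^3\one(|\Gamma|<\sqrt n,\ \Gamma\text{ meets }Q)$ it is at most $C\sqrt\alpha\,|Q|/n$.

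By Markov's inequality the following holds outside a set of $\MMM$-measure $Cn^3e^{-\cE}$. Dense components contribute at most $8\cE$ in (i), and at most $8\cE n+C\sqrt\alpha|Q|$ in (ii) for every $Q$. The components of $\cX_0\cup\cX_1$ that are not dense have total size at most $2n/\delta$, so they contribute at most $2n^2/\delta$ in (ii). Since $\cE=K\rho\ell n$ and $n^2=o(|Q|)$, thinness follows with $K'=8K\rho\ell+2/\delta$. It implies $|\cB|\leq|\cX_0|\leq\delta'n^3$. The other bound in \eqref{onOmega} comes from \eqref{ne} and Markov's inequality.
\end{proof}

A \emph{cycle} is a real function $f$ on the edges with $\partial f=0$. Let $\bar f$ be the cycle that equals $n^{-2}$ on the edges in the first coordinate direction and zero on the others. It is the uniform unit flow around the torus, and $\|\bar f\|_2^2=1/n$.

\begin{lemma}\label{flow}
Let $0<\alpha\leq1$ and $K'\geq1$, and let $n$ be large depending on $\alpha$ and $K'$. If $\cX$ is $(\alpha,K')$-thin, there are an integer-valued cycle $\gamma$ and a real function $A$ on the plaquettes, vanishing on $\cX$, such that
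\begin{equation}
f=\gamma+\partial A\quad\text{satisfies}\quad\|f-\bar f\|_2^2\leq\frac{C\alpha}{n}.
\end{equation}
The constant $C$ is universal.
\end{lemma}

It is important that $C$ does not depend on $K'$. The reason is that curves in three dimensions have zero capacity.

\begin{proof}
On the dual lattice, functions on plaquettes are $1$-forms, cycles are closed $2$-forms, $\partial$ is the exterior derivative $d$, and $\bar f=n^{-2}dx^2\wedge dx^3$. Call a $1$-form \emph{trivial} on a component $\Gamma$ if it agrees there with a gradient modulo $\ZZZ$. It is enough to find a closed $f$ with the stated bound and a $1$-form $A$, trivial on every component, such that $dA=f$ modulo $\ZZZ$. Indeed, the components are vertex-disjoint, so we can then subtract a gradient and an integer $1$-form to make $A$ vanish on $\cX$.

We use the following observation. A component with $|\Gamma|<n/4$ lies in a box of side $|\Gamma|$. On that box a closed $2$-form $g$ has a primitive $P_\Gamma g$, obtained by summing along the coordinate axes, with $|P_\Gamma g|\leq C|\Gamma|\sup|g|$. The supremum is taken over the box. If $dA=g$ modulo $\ZZZ$, then $A-P_\Gamma g$ is trivial on $\Gamma$. Moreover,
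\begin{equation}\label{primitive}
\sum_{\text{links of }\Gamma}|P_\Gamma g|^2\leq C|\Gamma|^3\sup|g|^2 .
\end{equation}
Components with $|\Gamma|\geq\sqrt n$ are called long. We fix a small number $r$ and then a large integer $J$, depending only on $\alpha$ and $K'$.

\emph{A tube.} Let $m=\lfloor rn\rfloor$. By averaging, there is a line in the first direction such that at most $50K'r^2n<m$ vertices of long components lie within $\ell^\infty$-distance $2m$ of it. Hence there is an $m'\in(m,2m]$ such that no such vertex has distance exactly $m'$. Every long component is either inside or outside this square cylinder.

Let $f_0=(2m)^{-2}dx^2\wedge dx^3$ on the concentric tube of half-width $m$, and $f_0=0$ elsewhere. Its flux is one. So there is a $1$-form $A_0$ supported in the tube with $dA_0=f_0$ modulo $\ZZZ$. There is also a $1$-form $A_1$ with $dA_1=\bar f-f_0$ and $|A_1|\leq C_r/n$. Both are found by summation in the two transverse variables.

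\emph{A logarithmic cutoff.} By (i), we can choose $\eta\in\{4^{-J},4^{-2J},\ldots,4^{-J^2}\}$ such that the components with $4^{-J}\eta n\leq|\Gamma|<\eta n$ have total size at most $K'n/J$. Let $d_*$ be the distance to the union of the components with $|\Gamma|\geq\eta n$. Because these are connected, at most $CK'nt^2$ vertices satisfy $d_*\leq t$, for $1\leq t\leq2\eta n$.

Let $\psi=1$ where $d_*\leq2^{-J}\eta n$, let $\psi=0$ where $d_*\geq\eta n$, and interpolate linearly in $\log d_*$. On a link we evaluate $\psi$ at the initial vertex. Set
\begin{equation*}
A_2=A_0+(1-\psi)A_1,\qquad f_2=\bar f-d(\psi A_1),
\end{equation*}
so that $dA_2=f_2$ modulo $\ZZZ$. The supremum of $|f_2-\bar f|$ over a neighborhood of radius $Cn^{9/10}$ of a vertex is bounded by the value at that vertex of
\begin{equation}\label{W}
W=\frac{C_r\,\one(d_*\leq2\eta n)}{Jn\max(d_*,2^{-J}\eta n)},\qquad\text{and}\qquad\sum W^2\leq\frac{C_rK'}{Jn}.
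\end{equation}
The last inequality follows by summing over the $O(J)$ dyadic ranges of $d_*$.

\emph{Corrections on the components.} We define a $1$-form $B$ supported on $\cX$. On a component with $|\Gamma|\geq4^{-J}\eta n$, put $B=-(1-\psi)A_1$ if $\Gamma$ is outside the cylinder, and $B=-(1-\psi)A_1-P_\Gamma f_0$ if it is inside. The term $(1-\psi)A_1$ vanishes on the components with $|\Gamma|\geq\eta n$. By the choice of $\eta$ and \eqref{primitive}, these components contribute to $\|B\|_2^2$ at most
\begin{equation*}
\frac{C_rK'}{Jn}+C\,\frac{(K'r^2n)^3}{(rn)^4}=\frac1n\Big(\frac{C_rK'}{J}+CK'^3r^2\Big).
\end{equation*}
On all smaller components put $B=-P_\Gamma f_2$. Since $|f_2|\leq C_r2^J/(\eta n^2)$, the long ones among them contribute at most $C_rK'4^{-J}/n$. By (ii) and \eqref{W}, the rest contribute at most $C\alpha(n^{-1}+\sum W^2)$.

Now $A=A_2+B$ is trivial on every component, and we take $f=f_2+dB$. Altogether,
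\begin{equation*}
n\|f-\bar f\|_2^2\leq C\alpha+CK'^3r^2+C_rK'/J .
\end{equation*}
The last two terms are less than $\alpha$ for suitable $r$ and $J$.
\end{proof}

\subsection{The Momentum as a Motion of the Belts}

For fixed $\omega$, formula \eqref{position} turns $F$ into a Lipschitz function $F(\xi,s)$ of the variables on the good edges. We write
\begin{equation*}
\nabla_e=\frac{\partial}{\partial\xi_e},\qquad\nabla_f=\sum_{e\notin\cB}f_e\nabla_e .
\end{equation*}
If $j$ is the particle in transit on $e$, then $\nabla_eF=\ell\,\hat e\cdot\nabla_{x_j}F$. The next lemma says that advancing the belts by $\bar f$ acts on $F$ like translating all $N$ particles by $L/N$.

\begin{lemma}\label{motion}
There is a complex number $\lambda=\lambda(\omega)$ with $\Im\,\lambda=\vartheta$ such that
\begin{equation}\label{motion_eq}
\int\sum_{e\notin\cB}\big(|\nabla_eF|^2+|\nabla_{s_e}F|^2\big)\,d\MMM\leq CKn,\qquad\int_\Omega\big|\nabla_{\bar f}F-\lambda F\big|^2d\MMM\leq\delta' .
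\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{belts}(c), a particle belongs to a selected tuple with probability at most $12/(c_1\bar n)$, given the paths. So \eqref{dirichlet} bounds the first integral by $C\ell^2(\cE+1)/\bar n\leq CKn$.

Let $\beta_j=1$ if $j$ is in transit on a good edge in the first direction, and $\beta_j=0$ otherwise. Writing $F_j=\partial F/\partial x_j^1$, we have
\begin{equation}\label{compare}
\nabla_{\bar f}F-DF=\frac{\ell}{n^2}\sum_j\Big(\beta_j-\frac1{3\bar n}\Big)F_j .
\end{equation}
Let $\bar\beta_j$ be the conditional mean of $\beta_j$ given the paths, anchors and labels. Put
\begin{equation*}
\beta_j^*=\frac2{\bar n}\int_0^1\one\big(x_j\in Q_{e_j}(t)\big)\,dt
\end{equation*}
if $e_j$ points in the first direction, and $\beta_j^*=0$ otherwise. For each $t$, the cubes $Q_e(t)$ of the edges in the first direction tile the torus. So, given the paths, the $\beta_j^*$ are independent with mean $1/(3\bar n)$.

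We split the bracket in \eqref{compare} into $\beta_j-\bar\beta_j$, $\bar\beta_j-\beta_j^*$ and $\beta_j^*-1/(3\bar n)$. Given the paths, anchors and labels, the choices on different edges have a range of dependence that does not depend on $L$. Hence the first and the third sums have conditional second moments at most $C'|\nabla F|^2$, with $C'$ independent of $L$. Their contribution to the squared $L^2(\MMM)$-norm of \eqref{compare} is $O(n^{-4}\cE)$, which tends to zero as $L\to\infty$.

For the second sum, note that $0\leq\bar\beta_j,\beta_j^*\leq C/\bar n$. By Lemma~\ref{belts}(c), $\bar\beta_j\leq\beta_j^*\bar n/n_{e_j}$ for eligible $j$, and $\bar\beta_j=0$ otherwise. Thus $\sum_j(\bar\beta_j-\beta_j^*)_+\leq2\sum_e|n_e-\bar n|/\bar n$. Since $n^3-\sum_j\beta_j\leq|\cB|$, it follows that
\begin{equation*}
\sum_j|\bar\beta_j-\beta_j^*|\leq\frac4{\bar n}\sum_e|n_e-\bar n|+|\cB|+\Big|\sum_j\beta_j^*-n^3\Big|+\Big|\sum_j(\beta_j-\bar\beta_j)\Big| .
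\end{equation*}
On $\Omega$ the first two terms are at most $\delta'n^3$. Given the paths, the last two have means of order $n^{3/2}$. By the Cauchy--Schwarz inequality and \eqref{dirichlet}, the second sum contributes at most $C\ell^2n^{-4}\bar n^{-1}\delta'n^3\cE\leq CK\delta'$ on $\Omega$. We have shown that $\int_\Omega|\nabla_{\bar f}F-DF|^2d\MMM\leq\delta'$.

In view of Lemma~\ref{transl}, it remains to replace $\sigma$ by $\sigma_0=\MMM[\sigma\,|\,\omega]$. By \eqref{sigma} and Lemma~\ref{belts}(b), given $\omega$, the difference $\sigma-\sigma_0$ is a sum over the good edges of centered variables bounded by $C\ell L/N$. They split into a bounded number of families of independent variables. Hoeffding's inequality gives
\begin{equation*}
\MMM\big[e^{(\sigma-\sigma_0)^2/b}\,\big|\,\omega\big]\leq2,\qquad b=Cn^3(\ell L/N)^2 .
\end{equation*}
By \eqref{PM} and Jensen's inequality, $\EEE(\sigma-\sigma_0)^2\leq b\,(6\cE+1)\leq CK/(\rho\ell)\leq\delta$. We take $\lambda=\sigma_0+i\vartheta$.
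\end{proof}

\subsection{Proof of the Key Lemma}\label{sec_key}

\begin{proof}[Proof of Lemma~\ref{key}]
\textbf{Periodicity.} Fix $\omega$, and let $\mathsf{E}_e$ be the average over $s_e$. For a set $T$ of good edges define
\begin{equation*}
F_T=\prod_{e\in T}(1-\mathsf{E}_e)\prod_{e\notin T\cup\cB}\mathsf{E}_e\;F .
\end{equation*}
The decomposition $F=\sum_TF_T$ is orthogonal in the variables $s$, and it commutes with the derivatives $\nabla_e$. The Poincar\'e inequality on the unit cube gives
\begin{equation}\label{sizeT}
\sum_T|T|\,\|F_T\|^2\leq C\sum_e\|\nabla_{s_e}F\|^2 .
\end{equation}
Let $\gamma$ be an integer cycle that vanishes on $\cB\cup T$. We claim that
\begin{equation}\label{period}
F_T(\xi+\gamma,s)=F_T(\xi,s)
\end{equation}
whenever $\xi$ and $\xi+\gamma$ have entries in $[-3,3]$. In $F_T$, the particles on the belts outside $T$ are averaged independently and uniformly over their cubes. Adding an integer to $\xi_e$ leaves the position of the cube in transit unchanged, and it transfers that number of cubes from one end cell to the other. Since $\partial\gamma=0$, the collection of all these cubes, counted with multiplicity, stays the same. As $F$ is symmetric, \eqref{period} follows. This is the only place where Bose statistics is used.

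\medskip\noindent
\textbf{Fourier expansion.} Call a plaquette \emph{free} if it has no edge in $\cB\cup T$. For integers $q=(q_p)$ indexed by the free plaquettes, let
\begin{equation*}
G(\zeta)=\int e^{-2\pi i\,q\cdot u}\,F_T(\partial u+\zeta,s)\prod_{p\text{ free}}du_p .
\end{equation*}
This is a Lipschitz function of $\zeta=(\zeta_e)_{e\notin\cB}$. It depends on the parameters $\omega$, $T$, $s$, $q$ and the remaining $u_p$. From now on $\nabla_e=\partial/\partial\zeta_e$, and norms refer to the probability density $\varrho(\zeta)\propto\prod_e(1-\zeta_e^2)^2$.

By \eqref{period} the integrand is periodic in each free $u_p$. Hence $\nabla_{\partial p}G=2\pi iq_pG$, and
\begin{equation}\label{sizeq}
\sum_pq_p^2\,\|G\|^2\leq C\sum_e\|\nabla_eG\|^2 .
\end{equation}
Let $f=\gamma+\partial A$, with $\gamma$ as in \eqref{period} and $A$ a real function supported on the free plaquettes. Substituting the fractional part of $u+A$ for $u$ and using \eqref{period}, we find
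\begin{equation}\label{shift}
G(\zeta+f)=e^{2\pi i\,q\cdot A}\,G(\zeta)
\end{equation}
whenever $\zeta$ and $\zeta+f$ have entries in $(-1,1)$.

By Lemma~\ref{belts}(b) and Parseval's identity, summing and integrating $\|G\|^2$ over all parameters with $\omega\in\Omega$ gives $\PPP(\Omega)\geq3/4$. In the same way, \eqref{motion_eq}, \eqref{sizeT} and \eqref{sizeq} bound the totals of $\sum_e\|\nabla_eG\|^2$, of $(|T|+|q|^2)\|G\|^2$ and of $\|\nabla_{\bar f}G-\lambda G\|^2$. By Markov's inequality there is one choice of the parameters, with $\omega\in\Omega$ and $G\neq0$, such that after normalizing $\|G\|=1$,
\begin{equation}\label{oneG}
|T|+\sum_pq_p^2+\sum_e\|\nabla_eG\|^2\leq CKn,\qquad\|\nabla_{\bar f}G-\lambda G\|\leq\delta' .
\end{equation}

Let $\cX_1$ consist of the plaquettes that contain an edge of $T$ or have $q_p\neq0$. Then $|\cX_1|\leq CKn\leq n/\delta$. Lemmas~\ref{Omega} and \ref{flow}, applied to $\cX_0\cup\cX_1$, give $f=\gamma+\partial A$ with $\|f-\bar f\|_2^2\leq\delta'/n$. On $\cB\cup T$ we have $\partial A=0$ and $|f|<1$, so $f=\gamma=0$ there. Also $q\cdot A=0$. From \eqref{shift} and \eqref{oneG} we conclude
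\begin{equation}\label{final}
G(\zeta+f)=G(\zeta),\qquad\|\nabla_fG-\lambda G\|\leq\delta',\qquad\|f\|_\infty^2\leq\frac{\delta'}n,\qquad\|f\|_2^2\leq\frac Cn .
\end{equation}

\medskip\noindent
\textbf{Conclusion.} Restrict $G$ and $\varrho$ to a line $t\mapsto\zeta+tf$. Then $G$ has period one on the interval where $\varrho>0$, and $\varrho$ is log-concave. Let $t_*$ be the point where $\varrho$ is maximal. Call the line \emph{wide} if $\varrho(t_*+4)$ or $\varrho(t_*-4)$ is at least $\frac12\varrho(t_*)$.

We first show that the other lines carry little weight. On such a line, log-concavity gives $\varrho(t+4)\leq\frac12\varrho(t)$ for all $t\geq t_*$, and similarly to the left. By periodicity, $[t_*-1,t_*+1]$ carries at least one eighth of $\int|G|^2\varrho\,dt$. Let
\begin{equation*}
\kappa(\zeta)=\sum_e\frac{f_e^2}{(1-|\zeta_e|)^2},
\end{equation*}
so that $|(\log\varrho)''|\leq4\kappa$ along the line. Suppose that $\kappa\leq10^{-3}$ at some point of $[t_*-1,t_*+1]$ where $\varrho>0$. Then $\varrho>0$ and $\kappa\leq4\cdot10^{-3}$ on $[t_*-4,t_*+4]$, and the line would be wide. So the lines that are not wide contribute to $\|G\|^2$ at most
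\begin{equation*}
C\int\kappa\,|G|^2\varrho\,d\zeta\leq C\sum_ef_e^2\big(1+\|\nabla_eG\|^2\big)\leq\delta' .
\end{equation*}
Here we used Hardy's inequality $\int_{-1}^1|g|^2\leq C\int_{-1}^1(1-x^2)^2(|g|^2+|g'|^2)$, followed by \eqref{oneG} and \eqref{final}.

On a wide line, $\int\varrho\,dt\geq2\varrho(t_*)$. Since $\varrho$ is unimodal, its periodization $\sum_{k\in\ZZZ}\varrho(t+k)$ differs from $\int\varrho\,dt$ by at most $\varrho(t_*)$. So the periodization varies by a factor of at most three. Expanding the periodic function $G$ in a Fourier series, we get
\begin{equation*}
\dist(\lambda,2\pi i\ZZZ)^2\int|G|^2\varrho\,dt\leq3\int|\nabla_fG-\lambda G|^2\varrho\,dt .
\end{equation*}
We integrate over the wide lines, which carry at least half of $\|G\|^2$. By \eqref{final}, $\dist(\lambda,2\pi i\ZZZ)\leq\delta'$. Since $\Im\,\lambda=\vartheta$, the lemma is proved.
\end{proof}

\subsection{Proof of the Theorems}\label{sec_proofs}

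Only the external potential fails to commute with $\cC$. By Assumption~\ref{ass},
\begin{equation}\label{comm}
\|[\cC,H_N]\|\leq L,\qquad\|[\cC,[\cC,H_N]]\|\leq\frac1{\rho L}.
\end{equation}
Let $g\in C_c^\infty(\RRR)$ be real and even with $\|g\|_2=1$, and let $\hat g$ be its unitary Fourier transform. By Plancherel's theorem, Taylor's formula and \eqref{comm},
\begin{equation}\label{IMS}
\int g(\cC-y)H_N\,g(\cC-y)\,dy=\int|\hat g(t)|^2e^{it\cC}H_Ne^{-it\cC}dt\leq H_N+\frac{\|g'\|_2^2}{\rho L}.
\end{equation}
The same holds for $H_N(\theta)$. So $\cC$ can be localized to any fixed precision at negligible cost.

\begin{proof}[Proof of Theorem~\ref{thm_barrier}]
Suppose that $\Psi$ violates the bound. We use \eqref{IMS} with $g$ supported in $[-\delta/20,\delta/20]$. For some $y$, the normalization $\Psi'$ of $g(\cC-y)\Psi$ satisfies $\langle\Psi',\Ht\Psi'\rangle\leq2K\rho L$. Moreover, $\|(\cC-y)\Psi'\|\leq\delta/20$ and $\dist(y,\ZZZ)\geq\varepsilon-\delta$.

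Take $\psi\in C_c^\infty(-1,1)$ with $0\leq\psi\leq1$ and $\psi=1$ on $[0,\frac12]$, and let $\Psi''=\psi(\Ht/8K\rho L)\Psi'$. Then $\|\Psi''\|^2\geq\frac12$. By \eqref{comm}, the commutator of $\cC$ with $\psi(\Ht/8K\rho L)$ has norm at most $C/\rho$. Hence $\|(D-2\pi iy)\Psi''\|\leq\delta\|\Psi''\|$ for large $\rho$. Lemma~\ref{key}, with $8K$ in place of $K$, gives $\dist(y,\ZZZ)\leq C_K\delta^c$. For small $\delta$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_dyn}]
Let $w=1/(\rho L)$. By the assumption on $\hat U$, the Hamiltonian only connects eigenvalues of $\cC$ that differ by less than $w$. For $0\leq k\leq\varepsilon\rho L/6-1$, choose smooth $1$-periodic functions $0\leq g_k\leq1$ with
\begin{equation*}
g_k=0\ \text{ where }\dist(\cdot,\ZZZ)\leq\tfrac\varepsilon2+3kw,\qquad g_k=1\ \text{ where }\dist(\cdot,\ZZZ)\geq\tfrac\varepsilon2+(3k+1)w .
\end{equation*}
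We take both transitions to be rescalings of a fixed profile. Then the Fourier coefficients of $g_k'$ have $\ell^1$-norm at most $C/w$. Writing $g_k$ for $g_k(\cC)$, we get from \eqref{comm}
\begin{equation*}
\|[g_k,[g_k,H_N]]\|\leq C_0\rho L,\qquad[g_k,[g_k,H_N]]=g_{k-1}\,[g_k,[g_k,H_N]]\,g_{k-1}
\end{equation*}
for $k\geq1$, with a universal $C_0$. For $\Psi$ in the range of $\Pi$ we have
\begin{equation*}
\langle g_k\Psi,\Ht g_k\Psi\rangle=\Re\langle g_k\Psi,g_k\Ht\Psi\rangle-\tfrac12\langle\Psi,[g_k,[g_k,H_N]]\Psi\rangle,
\end{equation*}
and $\Ht\Psi$ is again in the range of $\Pi$. We apply Theorem~\ref{thm_barrier} to the left side, with $\varepsilon/2$ and $K+e^2C_0$ in place of $\varepsilon$ and $K$. For $a_k=\|g_k\Pi\|$ this yields $(K+e^2C_0)a_k^2\leq Ka_k^2+C_0a_{k-1}^2$. So $a_k\leq e^{-k}$, and
\begin{equation}\label{agmon}
\big\|\one\big(\dist(\cC,\ZZZ)\geq\varepsilon-w\big)\Pi\big\|\leq Ce^{-\varepsilon\rho L/6}.
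\end{equation}
This implies the first bound in (a). The commutator $[Q_m,H_N]$ has norm at most $2N$, and it vanishes on the subspace where $\dist(\cC,\ZZZ)<\varepsilon-w$. By Duhamel's formula and \eqref{agmon},
\begin{equation*}
\|[Q_m,e^{-itH_N}]\Pi\|\leq CN|t|\,e^{-\varepsilon\rho L/6},
\end{equation*}
which gives the second bound.

For (b), Lemma~\ref{transl} shows that $\|(\cC-m)\Psi^{(m)}\|=\|\cC\Psi_0\|\leq(\rho L)^{-1/2}$. A direct computation gives
\begin{equation*}
\big(\Ht-4\pi^2m^2\rho L\big)\Psi^{(m)}=8\pi^2m\,\rho L\,(\cC-m)\Psi^{(m)} .
\end{equation*}
Therefore both $(1-Q_m)\Psi^{(m)}$ and $(1-\Pi)\Psi^{(m)}$ have norm at most $C_{K,\varepsilon}(\rho L)^{-1/2}$, and (b) follows from (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_twist}]
The unitary in \eqref{boost} shows that $E(\theta)$ is $2\pi$-periodic, so let $|\theta|\leq\pi$. The upper bound follows by using the real function $\Psi_0$ as a trial state.

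For the lower bound, \eqref{IMS} allows us to consider only states on which $|\cC-y|\leq\varepsilon'$, for some $y\in\RRR$ and a small fixed $\varepsilon'$. By \eqref{Htheta},
\begin{equation*}
H_N(\theta)=H_N(2\pi y)+\rho L\big[(\theta-2\pi y)^2-4\pi(\theta-2\pi y)(\cC-y)\big],
\end{equation*}
and $H_N(2\pi y)\geq E_0$ by the diamagnetic inequality. If $|y|\geq1$ or $\dist(y,\ZZZ)\leq2\varepsilon'$, then $|\theta-2\pi y|\geq|\theta|-4\pi\varepsilon'$, and the energy is at least $E_0+(\theta^2-C\varepsilon')\rho L$. In the remaining case we have $|\cC|\leq2$ and $\dist(\cC,\ZZZ)\geq\varepsilon'$. Then \eqref{Htheta} and Theorem~\ref{thm_barrier} with $K=9\pi^2$ show that the energy is at least $E_0+\pi^2\rho L$.
\end{proof}

\end{document}
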